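\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\usepackage{enumitem}
\setenumerate{label=(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ku}{\mathit{ku}}
\newcommand{\tG}{\widetilde{\Gamma}}

\title[A continuum of quasimorphisms for contactomorphisms]{A continuum of quasimorphisms and infinite-dimensional Hofer flats for contactomorphisms of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  For $n\ge 12$, this paper produces a continuum of linearly independent monotone quasimorphisms on the universal cover of the contactomorphism group of $\R P^{2n-1}$. Thus Givental's non-linear Maslov index is far from being the only one. Their differences descend to the contactomorphism group itself. It follows that this group is not uniformly perfect, and that it contains an infinite-dimensional normed space, isometrically embedded for Shelukhin's Hofer distance. The proof combines generating functions with connective $K$-theory and the Hahn--Banach theorem.
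\end{abstract}

\maketitle

\section{Introduction}

Let $Y=\R P^{2n-1}$, with its standard contact structure. This paper is about the large scale geometry of the group of contactomorphisms of $Y$, as measured by quasimorphisms, by the Hofer distance of \cite{She17}, and by the partial order of \cite{EP00}.

Lower bounds for the Hofer distance come from homological measurements. In \cite{Can23}, Cant obtains them on Liouville fillable manifolds from barcodes and spectral invariants over $\F_2$, and asks how these compare with other measurements of contactomorphisms. On projective space the corresponding invariant is Givental's non-linear Maslov index \cite{Giv90}, which is also defined over $\F_2$. It is a monotone quasimorphism on the universal cover of the group, and it underlies the proof in \cite{EP00} that $Y$ is orderable. See \cite{The98,BS07,BZ15,CS15,GKPS21,CKZ26} for its applications and variants.

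Givental's index detects one unbounded direction, namely the Reeb flow. Since that flow is periodic, the index gives no information on the size of the group itself. Hedicke and Shelukhin \cite[\S1]{HS24} ask whether a contactomorphism group containing a positive loop can have infinite Hofer diameter. They expect that it can, and they record a suggestion of Dimitroglou Rizell that the diameter is finite for $\R P^3$. We show that for $n\ge 12$ there is a continuum of independent unbounded directions. Our argument says nothing about $\R P^3$.

For Hamiltonian diffeomorphisms of $S^2$, the analogous problem is the Kapovich--Polterovich question, solved in \cite{CGHS24,PS23}. A continuum of quasimorphisms for $S^2\times S^2$ is built in \cite{FOOO19}. These constructions rely on the symplectic area, which contactomorphisms do not preserve. We know of no earlier example of a closed contact manifold whose contactomorphism group has infinitely many independent homogeneous quasimorphisms.

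\subsection{Definition of terms and statement of results}

\subsubsection{Contactomorphisms of projective space}

Let $V=\C^n$, with its real inner product, and set:
\begin{equation*}
  \omega(u,v)=\langle iu,v\rangle,\qquad X_H=i\nabla H,\qquad r(z)=\pi\abs{z}^2.
\end{equation*}
Then $Y=\set{r=1}/\pm$, and $\frac12\omega(z,\cdot)$ induces a contact form $\alpha$ with Reeb flow $R_t=e^{2\pi it}$. A function on a real vector space is \emph{homogeneous} if $H(tz)=t^2H(z)$ for all $t\in\R$. Contact isotopies of $Y$ are the same as Hamiltonian isotopies of $V\setminus 0$ generated by homogeneous functions $H_t$; the contact Hamiltonian is $H_t/r$.

Write $\Gamma$ for the identity component of the contactomorphism group and $\tG$ for its universal cover. An element of $\tG$ acts on $V$, commuting with real scalars. The relation $\varphi\le\psi$ means that $\psi\varphi^{-1}$ is generated by a non-negative Hamiltonian. Quasimorphisms and the Hofer norm $\norm{\cdot}_\alpha$ are recalled in \S\ref{sec:additional}.

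\subsubsection{A family of commuting flows}

Suppose $n\ge 12$, and write $z=(Z,z')$, where $Z$ is a complex $3\times 4$ matrix and $z'\in\C^{n-12}$. The group $G=\mathrm{SU}(3)$ acts on $Z$ by left multiplication. Introduce its moment map and a function on $Y$:
\begin{equation*}
  \Phi(z)=\pi\left(ZZ^*-\tfrac13\abs{Z}^2\,\mathrm{Id}\right),\qquad f=\mathrm{tr}(\Phi^2)/r^2.
\end{equation*}
For $h\in C^\infty(\R)$, let $\varphi_h\in\tG$ be the time-one map of the Hamiltonian $r\cdot h(f)$. Because $r$ and $f$ Poisson commute, $h\mapsto\varphi_h$ is a homomorphism.

\subsubsection{A continuum of quasimorphisms}

The main result is:

\begin{theorem}\label{theorem:main}
  Let $n\ge 12$. There are monotone homogeneous quasimorphisms $\mu_a:\tG\to\R$, for $0\le a\le 1/(2n^2)$, with uniformly bounded defects, so that:
  \begin{enumerate}
  \item $\mu_a(\varphi_h)=h(a)$ for all $h$, and hence the $\mu_a$ are linearly independent;
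  \item $\abs{\mu_a(\varphi)}\le\norm{\varphi}_\alpha$ for all $\varphi\in\tG$;
  \item the restriction of $\mu_a$ to $\pi_1(\Gamma)$ does not depend on $a$;
  \item $\mu_a$ vanishes on any isotopy supported in a compact set which is displaced by an element of $\Gamma$.
  \end{enumerate}
\end{theorem}

The proof is completed in \S\ref{sec:proof}.

\subsubsection{Strategy of the proof and sources of the ideas}

A generating function assigns to a contact isotopy a space with a free involution, and Givental applies the mod $2$ cohomological index to this space. His argument works for any index which is monotone and additive under joins. We order spaces with involution using connective $K$-theory, and obtain a compact convex set of additive indices from the Hahn--Banach theorem.

Each index gives a quasimorphism, whose restriction to the flows $\varphi_h$ is a probability measure on $\R$. Let $\Sigma$ be the closure of the union of the supports of these measures. A Mayer--Vietoris argument shows that each point of $\Sigma$ occurs as a Dirac measure, and that $\Sigma$ is \emph{connected}. Connectedness comes down to the fact that the $2$-adic integers form a local ring. It then suffices to find two points of $\Sigma$. Mod $2$ cohomology gives the point $0$, and $K$-theory gives a positive one. Roughly speaking, the two theories disagree because $\binom42$ is even but not divisible by $4$.

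The order is modelled on local equivalence in Seiberg--Witten theory \cite{Sto20}, and the use of Hahn--Banach follows \cite{GH76}. That $K$-theory improves on the cohomological index is classical; see \cite{Stz89}. The Mayer--Vietoris argument is an analogue of results in \cite{HLS16,Var21}, and families of loops were used to bound Hofer's distance in \cite{Sav08}. The example was suggested by the Lagrangians of \cite{Iri17}, and by the dependence of spectral invariants on coefficients studied in \cite{KS24}.

\subsection{Consequences of the main result}

Throughout this subsection, $n\ge12$ and $J=(0,1/(2n^2))$.

\subsubsection{Flats for Shelukhin's Hofer distance}

\begin{prop}
  The homomorphism $h\mapsto\varphi_h$ embeds $C^\infty_c(J)$, with the uniform norm, isometrically in $\tG$. On the subspace of functions which are odd about the midpoint of $J$, the induced map to $\Gamma$ is also isometric. In particular, $\Gamma$ has infinite Hofer diameter, although it contains a positive loop.
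\end{prop}
\begin{proof}
  Clearly $\norm{\varphi_h}_\alpha\le\max\abs{h}$, and (i) and (ii) give the opposite inequality. Any other lift of the same element of $\Gamma$ has the form $\theta\varphi_h$, where $\theta\in\pi_1(\Gamma)$ is central. By (iii), $\mu_a(\theta\varphi_h)=c+h(a)$ for a constant $c$. So $\norm{\theta\varphi_h}_\alpha\ge\frac12(\max h-\min h)$, which equals $\max\abs{h}$ when $h$ is odd.
\end{proof}

\subsubsection{Failure of uniform perfectness}

The group $\Gamma$ is perfect \cite{Ryb10}. The identity component of the diffeomorphism group of a closed odd-dimensional manifold is even uniformly perfect \cite{Tsu08}. In contrast:

\begin{prop}
  The space of homogeneous quasimorphisms on $\Gamma$ has uncountable dimension. The commutator length is an unbounded conjugation invariant norm on $\Gamma$.
\end{prop}
\begin{proof}
  By (iii), the differences $\mu_a-\mu_0$, $a\in J$, descend to $\Gamma$, and by (i) they are independent. A quasimorphism is bounded on products of any fixed number of commutators.
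\end{proof}

The norms of \cite{CS15,FPR18} were previously shown to be unbounded on $\tG$ by following the Reeb flow, which is a loop in $\Gamma$.

\subsubsection{Relative growth}

For $\varphi,\psi\in\tG$ generated by positive Hamiltonians, \cite{EP00} defines:
\begin{equation*}
  \gamma(\varphi,\psi)=\lim_{k\to\infty}\tfrac1k\min\set{p\in\Z:\varphi^p\ge\psi^k},
\end{equation*}
and the pseudo-distance $\max\set{\log\gamma(\varphi,\psi),\log\gamma(\psi,\varphi)}$.

\begin{prop}
  The map $h\mapsto\varphi_{\exp h}$ is an isometric embedding of $C^\infty_c(J)$ for this pseudo-distance.
\end{prop}
\begin{proof}
  Comparing Hamiltonians gives $\log\gamma(\varphi_{\exp h},\varphi_{\exp h'})\le\max(h'-h)$. Monotonicity gives $\gamma(\varphi,\psi)\ge\mu_a(\psi)/\mu_a(\varphi)$ for every $a$, so equality holds.
\end{proof}

\subsubsection{A continuum of non-displaceable sets}

Applying (i) and (iv) to a narrow bump function yields:

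\begin{prop}
  None of the pairwise disjoint sets $f^{-1}(a)\subset Y$, $a\in\overline{J}$, can be displaced by a contact isotopy.\hfill$\square$
\end{prop}

\subsection{Additional definitions}\label{sec:additional}

\subsubsection{Quasimorphisms}

A function $\mu$ on a group is a \emph{quasimorphism} if its \emph{defect} $D=\sup\abs{\mu(\varphi\psi)-\mu(\varphi)-\mu(\psi)}$ is finite. It is \emph{homogeneous} if $\mu(\varphi^k)=k\mu(\varphi)$ for $k\in\Z$, and it is then additive on commuting elements. The \emph{homogenization} $\lim\mu(\varphi^k)/k$ is a homogeneous quasimorphism within distance $D$ of $\mu$. A function on $\tG$ is \emph{monotone} if it preserves $\le$.

\subsubsection{Shelukhin's Hofer distance}

For $\varphi$ in $\tG$ or in $\Gamma$, let $\norm{\varphi}_\alpha$ be the infimum of $\int_0^1\max\abs{H_t/r}\,dt$ over all Hamiltonians generating $\varphi$. The distance between $\varphi$ and $\psi$ is $\norm{\psi\varphi^{-1}}_\alpha$; see \cite{She17}.

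\subsection{Further questions}

\subsubsection{Low dimensions}

The hypothesis $n\ge12$ is only used to define $f$. What is the least $n$ for which $\tG$ has two independent homogeneous quasimorphisms?

\subsubsection{Barcodes over connective $K$-theory}

Suppose the persistence module of \cite{Can23} is lifted to modules over connective $K$-theory. For which Liouville manifolds does the lift give better lower bounds on the Hofer distance?

\subsubsection{Completeness}

Is there a constant $C$ so that $\varphi\ge\mathrm{id}$ whenever all the quasimorphisms of \S\ref{sec:definition-qm} exceed $C$ on $\varphi$?

\section{Quasimorphisms associated to additive indices}

Additive indices are constructed in \S\ref{sec:indices}, and are turned into quasimorphisms in \S\ref{sec:gf}. These two subsections hold for every $n$. Three estimates for the flows $\varphi_h$ are proved in \S\ref{sec:mv}--\S\ref{sec:mod2}, and are combined in \S\ref{sec:proof}.

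\subsection{Additive indices}\label{sec:indices}

\subsubsection{Free spaces}

A \emph{free space} is a paracompact space with a free action of $C_2=\set{\pm1}$ which has the equivariant homotopy type of a countable, finite-dimensional, free CW complex. The empty space is allowed. Write $A+B$ for the join and $kA$ for the $k$-fold join. Write $[j]$ for the antipodal sphere $S^{j-1}$, so that $[0]=\emptyset$ and $[j]+[j']=[j+j']$. Every free space maps equivariantly to some $[j]$.

Let $A^\diamond$ be the homotopy cofibre of $A_+\to S^0$, so that $(A+B)^\diamond\simeq A^\diamond\wedge B^\diamond$. The double cover $A\to A/\pm$ determines a class $\eta\in H^1(A/\pm;\F_2)$ and a complex line bundle $L$.

\subsubsection{The degree of a morphism}

Let $\ku$ be the connective complex $K$-theory spectrum. We work in the homotopy category of $\ku$-modules with a $C_2$-action in the Borel sense, i.e., local systems of $\ku$-modules on $BC_2$. Set $X(A)=\ku\wedge A^\diamond$.

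We use the following standard facts; see \cite{GM95} and \cite[\S I.3]{NS18}. The Thom isomorphism identifies $X([2])$ with $\Sigma^2\ku$. The inclusion $X([0])\to X([2])$ then becomes the Euler class $x$ in:
\begin{equation}\label{eq:ku}
  \ku^*(BC_2)=\Z[\beta][[x]]/(2x+\beta x^2),\qquad \abs{x}=2,\quad\abs{\beta}=-2,
\end{equation}
and $\beta x$ maps to $L-1$ in periodic $K$-theory. The Tate construction $T=(-)^{tC_2}$ is exact and lax monoidal, and it vanishes on induced objects. The homotopy ring of $T(\ku)$ is obtained from \eqref{eq:ku} by inverting $x$. In particular:
\begin{equation*}
  \pi_0T(\ku)=\Z[[\beta x]]/(2+\beta x)=\Z_2,
\end{equation*}
the ring of $2$-adic integers.

For a free space $A$, the object $\ku\wedge A_+$ has a finite filtration with induced quotients. Hence $T(\ku)\to T(X(A))$ is an equivalence. So a morphism $X(A)\to X(B)$ induces multiplication by an element of $\Z_2$, which we call its \emph{degree}. The degree is additive, is multiplicative under composition, and is unchanged by smashing with the identity of any $C^\diamond$. An equivariant map $A\to B$ induces a morphism of degree $1$. From \eqref{eq:ku} one reads off:
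\begin{enumerate}[label=(K\arabic*)]
\item every morphism $X([2j])\to\Sigma X([2j'])$ is zero;
\item if $j<j'$, a morphism $X([2j])\to X([2j'])$ is determined by its degree;
\item a morphism whose degree is a unit can be multiplied by an element of $\ku^0(BC_2)$ so as to have degree $1$.
\end{enumerate}

\subsubsection{A preorder on free spaces}

Write $A\preceq B$ if there is a morphism $X(A)\to X(B)$ whose degree is a unit. This relation is transitive and compatible with joins. Since $X([j])$ is invertible, $A+[j]\preceq B+[j]$ implies $A\preceq B$.

\begin{lemma}\label{lemma:obstructions}
  \textup{(a)} If $[j]\preceq A$ and $\eta^k=0$ in $H^*(A/\pm;\F_2)$, then $j\le k$.

  \textup{(b)} If $A\preceq[2j]$ and $j>0$, then $(L-1)^j=0$ in $K(A/\pm)$.
\end{lemma}
\begin{proof}
  For (a), the class $\eta^k\in H^k(BC_2;\F_2)$ extends to $y\in\widetilde{H}^k_{C_2}(A^\diamond;\F_2)$. Extend the scalars of the morphism $X([j])\to X(A)$ along $\ku\to H\F_2$. Its degree becomes $1\in\F_2$, so the pullback of $y$ is non-zero in Tate cohomology. This pullback lies in $\widetilde{H}^k_{C_2}([j]^\diamond;\F_2)=H^{k-j}(BC_2;\F_2)$, and so $k\ge j$.

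  For (b), by (K2) and (K3) we may suppose that $X([0])\to X(A)\to X([2j])$ is $x^j$. The cofibre sequence defining $A^\diamond$ shows that $x^j=0$ in $\ku^*(A/\pm)$.
\end{proof}

In particular, $[j]\preceq[j']$ holds only if $j\le j'$. Define the finite numbers:
\begin{equation*}
  \nu^+(A)=\min\set{j:A\preceq[j]},\qquad\nu^-(A)=\max\set{j:[j]\preceq A}.
\end{equation*}
Under joins, $\nu^+$ is subadditive and $\nu^-$ is superadditive.

\subsubsection{Existence of additive indices}

An \emph{additive index} is a real-valued function $\iota$ on free spaces which preserves $\preceq$ and satisfies:
\begin{equation*}
  \iota(A+B)=\iota(A)+\iota(B),\qquad\iota([1])=1.
\end{equation*}
Necessarily $\nu^-\le\iota\le\nu^+$. The set $\mathcal{I}$ of additive indices is therefore compact for pointwise convergence.

\begin{lemma}\label{lemma:hb}
  The set $\mathcal{I}$ is non-empty, and every free space $A$ satisfies:
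  \begin{equation*}
    \max_{\iota\in\mathcal{I}}\iota(A)=\lim_{k\to\infty}\frac{\nu^+(kA)}{k},\qquad
    \min_{\iota\in\mathcal{I}}\iota(A)=\lim_{k\to\infty}\frac{\nu^-(kA)}{k}.
  \end{equation*}
\end{lemma}
\begin{proof}
  Form the Grothendieck group of homotopy types of free spaces under join, and put $e=[1]$. Declare $B-B'\ge0$ if $B'+C\preceq B+C$ for some $C$. Iterating this relation gives $mB'+C\preceq mB+C$, and hence:
  \begin{equation}\label{eq:cancel}
    mB'\preceq mB+[\nu^+(C)]\quad\text{for all }m\ge1.
  \end{equation}
  In particular, $je\ge0$ forces $j\ge0$. Every element lies between two multiples of $e$, so:
  \begin{equation*}
    q(y)=\inf\set{j/k:j\in\Z,\ k\ge1,\ ky\le je}
  \end{equation*}
  is finite and sublinear, with $q(\pm e)=\pm1$ and $q(y)\le0$ for $y\le0$.

  Apply the Hahn--Banach theorem over $\Q$. For each $y$ there is a homomorphism $\iota\le q$ to $\R$ with $\iota(y)=q(y)$, and any homomorphism below $q$ is an additive index. By \eqref{eq:cancel} and cancellation of spheres:
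  \begin{equation*}
    q(A)\ge\lim\nu^+(kA)/k,\qquad -q(-A)\le\lim\nu^-(kA)/k.
  \end{equation*}
  Take $y=\pm A$. The opposite inequalities follow from $\nu^-\le\iota\le\nu^+$.
\end{proof}

\subsubsection{Unions along a sphere}

The next lemma is the reason for choosing $\ku$.

\begin{lemma}\label{lemma:pushout}
  If $A$ is the homotopy pushout of equivariant maps $A_0\leftarrow[2d]\to A_1$, then $\nu^\pm(A)\le\max\set{\nu^\pm(A_0),\nu^\pm(A_1)}+2$ for both signs.
\end{lemma}
\begin{proof}
  There is an exact triangle $X([2d])\to X(A_0)\oplus X(A_1)\to X(A)$.

  Let $2j$ be the least even number exceeding both $\nu^+(A_i)$, so that $j>d$. By (K3), choose morphisms $X(A_i)\to X([2j])$ of degree $1$. They agree on $X([2d])$ by (K2), and so extend to a morphism on $X(A)$ of degree $1$. Thus $\nu^+(A)\le 2j$.

  Next suppose that $X([2j])\to X(A)$ has unit degree. By (K1) it lifts to $X(A_0)\oplus X(A_1)$. The degrees of the two components add up to a unit of the local ring $\Z_2$, so one of them is a unit. Thus $[2j]\preceq A_0$ or $[2j]\preceq A_1$.
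\end{proof}

\subsubsection{Homology spheres}

\begin{lemma}\label{lemma:sphere}
  If $A^\diamond$ has the integral homology of $S^j$, then $\iota(A)=j$ for all $\iota\in\mathcal{I}$.
\end{lemma}
\begin{proof}
  Both $X([2j])$ and $X(2A)$ have underlying module $\Sigma^{2j}\ku$. In both cases $C_2$ acts on homotopy groups by the square of a sign, hence trivially. The homotopy fixed point spectral sequence for morphisms between them starts from $H^p(C_2;\pi_q\ku)$. It collapses, since this group vanishes unless $p$ and $q$ are even. So an underlying equivalence lifts to an equivariant one. It and its inverse have unit degree, and hence $2\iota(A)=2j$.
\end{proof}

\subsubsection{Negative cones}

For a continuous homogeneous function $F$ on a finite-dimensional real vector space $E$, consider the free space $A(F)=\set{F<0}/\R_{>0}$.

\begin{lemma}\label{lemma:cones}
  \textup{(a)} $A(F\oplus F')\preceq A(F)+A(F')\preceq A(F\oplus F')$.

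  \textup{(b)} If $E'\subset E$ has codimension $c$, then $A(F|_{E'})\preceq A(F)\preceq A(F|_{E'})+[c]$.
\end{lemma}
\begin{proof}
  Suppose a free space is covered by two invariant open sets, which map equivariantly to $B$ and $B'$. Then a partition of unity gives an equivariant map to $B+B'$. Cover $A(F\oplus F')$ by $\set{F<0}$ and $\set{F'<0}$. Cover $A(F)$ by a tubular neighborhood of $A(F|_{E'})$ and by the complement of $E'$, which maps to the sphere of $E/E'$. The other two relations come from inclusions.
\end{proof}

\subsection{Generating functions}\label{sec:gf}

This subsection follows \cite{Giv90,The98}, with the coordinates of \cite{All22}. We include proofs, since a general additive index has no cohomological description.

\subsubsection{Elementary functions}

A homogeneous function $S$ on $V$, smooth away from $0$, is \emph{elementary} if its Hessian has norm less than $1$. It is \emph{small} if this norm is less than $1/10$. An elementary function defines a symplectic map:
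\begin{equation*}
  \phi_S:w-\tfrac12X_S(w)\longmapsto w+\tfrac12X_S(w).
\end{equation*}
The path $t\mapsto\phi_{tS}$ makes it an element of $\tG$. Every isotopy which stays $C^1$-close to the identity on $\set{r=1}$ has the form $\phi_{S_t}$, for unique elementary functions $S_t$. Its Hamiltonian satisfies the Hamilton--Jacobi equation:
\begin{equation}\label{eq:hj}
  \partial_tS_t(w)=H_t\left(w+\tfrac12X_{S_t}(w)\right).
\end{equation}
In particular, $H_t\ge0$ implies $S_t\ge0$, and the time-$\epsilon$ map of an autonomous $H$ has elementary function $\epsilon H+O(\epsilon^2)r$.

\subsubsection{Words}

A \emph{word} is a sequence $\mathbf{S}=(S_1,\dots,S_N)$ of elementary functions. Its \emph{product} is $\phi_{S_N}\cdots\phi_{S_1}\in\tG$. On $V^N$ define:
\begin{gather*}
  Q_N(w)=2\sum_{j<l}(-1)^{l-j-1}\omega(w_j,w_l),\qquad u(w)=\sum_j(-1)^{j-1}w_j,\\
  F_{\mathbf{S}}(w)=Q_N(w)-\sum_jS_j(w_j),
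\end{gather*}
and abbreviate $A(\mathbf{S})=A(F_{\mathbf{S}})$. Directly from the definition:
\begin{equation}\label{eq:concat}
  Q_{N+N'}(w,w')=Q_N(w)+Q_{N'}(w')+2(-1)^{N-1}\omega(u(w),u(w')).
\end{equation}

Suppose that $N$ is odd. There is a unique $N$-periodic sequence $z_j$ with $w_j=\frac12(z_{j-1}+z_j)$. It has $z_0=u(w)$, and one computes:
\begin{equation}\label{eq:gradient}
  i\nabla_{w_j}F_{\mathbf{S}}=z_j-z_{j-1}-X_{S_j}(w_j).
\end{equation}
So $w$ is critical exactly when $z_j=\phi_{S_j}(z_{j-1})$ for all $j$, and critical points correspond to fixed points of the product in $V$. Formula \eqref{eq:gradient} also diagonalizes $Q_N$. The Fourier modes $w_j=e^{2\pi ijk/N}v$, with $v\in V$ and $\abs{k}<N/2$, are orthogonal eigenspaces, and on the $k$th one:
\begin{equation}\label{eq:fourier}
  Q_N(w)=\tan(\pi k/N)\sum_j\abs{w_j}^2.
\end{equation}

\subsubsection{The index of a word}

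Fix $\iota\in\mathcal{I}$ and set $I(\mathbf{S})=\iota(A(\mathbf{S}))-nN$.

\begin{lemma}\label{lemma:words}
  \textup{(a)} Each of $A(\mathbf{S},\mathbf{S}')$ and $A(\mathbf{S})+A(\mathbf{S}')$ is $\preceq$ the join of the other with $[2n]$. Hence $\abs{I(\mathbf{S},\mathbf{S}')-I(\mathbf{S})-I(\mathbf{S}')}\le2n$.

  \textup{(b)} $I(\mathbf{S},0,0)=I(\mathbf{S})$.

  \textup{(c)} $I$ is constant along a path of words of odd length whose products have no non-zero fixed points.

  \textup{(d)} If two words of odd length consist of small functions and have the same product in $\tG$, then their values of $I$ differ by at most $4n$.
\end{lemma}
\begin{proof}
  (a) By \eqref{eq:concat}, the functions $F_{(\mathbf{S},\mathbf{S}')}$ and $F_{\mathbf{S}}\oplus F_{\mathbf{S}'}$ agree on $\set{u(w)=0}$, which has codimension $2n$. Apply Lemma \ref{lemma:cones}.

  (b) With $v=(-1)^{N-1}u(w)$, one has:
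  \begin{equation}\label{eq:stabilize}
    F_{(\mathbf{S},0,0)}(w,a,b)=F_{\mathbf{S}}(w)+2\omega(a-v,b-v).
  \end{equation}
  The quadratic form $\omega(a,b)$ has index $2n$. Apply Lemma \ref{lemma:cones}(a).

  (c) By \eqref{eq:gradient} and Euler's identity, $0$ is a regular value of each $F_{\mathbf{S}}$ on the unit sphere. So the equivariant homotopy type of $A(\mathbf{S})$ does not change.

  (d) Regard each word as a path in $\Gamma$ with marked times, by concatenating the paths $\phi_{tS_j}$. Appending zeros adds marks at the endpoint. These can be slid, one at a time, to any positions, since $\phi_{tS}\phi_{sS}^{-1}$ is elementary when $S$ is small and $s,t\in[0,1]$. Arrange that both words have the same fine set of marks, and sample a homotopy between the two paths at these times. So, after appending pairs of zeros, the words are joined by a path of words $\mathbf{S}^\lambda$ with constant product $\varphi$.

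  For generic $g\in\mathrm{Sp}(V)$ near the identity, $g\varphi$ has no non-zero fixed point. Indeed, the equation $g\varphi(z)=z$ cuts out a submanifold of codimension $2n$ in $\mathrm{Sp}(V)\times S^{2n-1}$. Let $S_g$ be the elementary function of $g$. By (c), the number $\iota(A(\mathbf{S}^\lambda,S_g,0))$ is constant. By Lemma \ref{lemma:cones}(b), it exceeds $\iota(A(\mathbf{S}^\lambda))$ by a number in $[0,4n]$.
\end{proof}

\subsubsection{Definition of the quasimorphisms}\label{sec:definition-qm}

For each $\varphi\in\tG$, choose a word of small functions, of odd length, with product $\varphi$. Let $I(\varphi)$ be its value of $I$. Applying Lemma \ref{lemma:words} to words $(\mathbf{S},\mathbf{S}',0)$ shows that $I$ is a quasimorphism of defect at most $9n$. Define:
\begin{equation*}
  \mu_\iota(\varphi)=\lim_{k\to\infty}\frac{I(\varphi^k)}{2nk}.
\end{equation*}
This is a homogeneous quasimorphism, with defect bounded independently of $\iota$. The convergence is uniform in $\iota$, so $\mu_\iota(\varphi)$ is a continuous function on $\mathcal{I}$.

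\begin{prop}\label{prop:properties}
  Each $\mu_\iota$ is monotone, satisfies $\mu_\iota(R_t)=t$, and has properties \textup{(ii)} and \textup{(iv)} of Theorem \ref{theorem:main}.
\end{prop}
\begin{proof}
  Let $\varphi\le\psi$, and let $\mathbf{S}$ be the word chosen for $\varphi$. By \eqref{eq:hj}, $\psi$ is the product of a word $(\mathbf{S},\mathbf{T})$, where $\mathbf{T}$ consists of an even number of non-negative small functions. Then $A(\mathbf{S},0,\dots,0)\subset A(\mathbf{S},\mathbf{T})$, so $I(\varphi)\le I(\psi)+4n$. Since $\varphi^k\le\psi^k$, monotonicity follows.

  For $t$ near $0$, the elementary function of $R_t$ is $\tan(\pi t)\abs{w}^2$. By \eqref{eq:fourier}, repeating it $N$ times gives a quadratic form of index $nN+2nNt+O(1)$. So $\mu_\iota(R_t)=t$, first for small $t$ and then for all $t$. If $\norm{\varphi}_\alpha<c$, then composing an isotopy with a reparametrized Reeb flow shows $R_{-c}\le\varphi\le R_c$. This gives (ii).

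  For (iv), let $\varphi$ be generated in a compact set which $\psi$ displaces. After a small linear perturbation, $\psi$ has no non-zero fixed point in $V$. The same then holds for $\psi\varphi'$, whenever $\varphi'$ is generated in that compact set. Write $\varphi^k$ as a product of an even number of short pieces of the isotopy, and shrink the pieces to the identity. Lemma \ref{lemma:words}(c,d) shows that $I(\psi\varphi^k)$ is bounded in $k$. Hence $\mu_\iota(\varphi)=0$.
\end{proof}

\subsubsection{Values on loops}

\begin{prop}\label{prop:loops}
  For $\theta\in\pi_1(\Gamma)$, the number $\mu_\iota(\theta)$ does not depend on $\iota$.
\end{prop}
\begin{proof}
  Replacing $\theta$ by $\theta^2$, suppose that it acts as the identity on $V$. Let $\mathbf{S}$ be a word of odd length with product $\theta$. For $c\in V$, consider the function:
  \begin{equation*}
    F_c(v)=F_{\mathbf{S}}(v+(c,0,\dots,0)),\qquad v\in\ker u.
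  \end{equation*}
  By \eqref{eq:gradient}, a point is critical when there is a Lagrange multiplier $\lambda\in V$ with:
  \begin{equation*}
    z_j-z_{j-1}-X_{S_j}(w_j)=2(-1)^{j-1}\lambda,\qquad 1\le j\le N.
  \end{equation*}
  This says that $z_j+(-1)^j\lambda$ is an orbit of the maps $\phi_{S_j}$ from $c+\lambda$ to $c-\lambda$. Since the product acts as the identity, $\lambda=0$, and there is exactly one critical point. For $c\ne0$ it is non-degenerate, by the same argument applied to the linearized maps. For $c=0$ it is the origin, and so $\abs{\nabla F_0(v)}\ge\delta\abs{v}$ for some $\delta>0$.

  Fix $c\ne0$. Since $\nabla F_{\mathbf{S}}$ is Lipschitz, outside a fixed compact set one has:
  \begin{equation*}
    \abs{\nabla F_{tc}(v)}\ge\tfrac12\delta\abs{v},\qquad\abs{\partial_tF_{tc}(v)}\le C\abs{v},\qquad t\in[0,1].
  \end{equation*}
  Thus $F_c$ satisfies the Palais--Smale condition, and for large $b$ a bounded vector field carries $\set{F_0<-b}$ to $\set{F_c<-b}$. Morse theory shows that $H_*(\ker u,\set{F_0<0})$ is a single copy of $\Z$, in some degree $j$. By Lemmas \ref{lemma:sphere} and \ref{lemma:cones}(b), $\iota(A(\mathbf{S}))\in[j,j+2n]$ for every $\iota$. Apply this to the powers of $\theta$.
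\end{proof}

\subsubsection{Extreme values}

For a small function $S$, let $A_N(S)=A(S,\dots,S)$, with $N$ letters.

\begin{lemma}\label{lemma:extreme}
  The maximum and minimum of $\mu_\iota(\phi_S)$ over $\iota\in\mathcal{I}$ are, respectively:
  \begin{equation*}
    \lim_{N\to\infty}\frac{\nu^+(A_N(S))-nN}{2nN}\qquad\text{and}\qquad\lim_{N\to\infty}\frac{\nu^-(A_N(S))-nN}{2nN}.
  \end{equation*}
\end{lemma}
\begin{proof}
  Write $A_N=A_N(S)$. By Lemma \ref{lemma:words}(a), $\nu^+(A_N)+2n$ is subadditive and $\nu^-(A_N)-2n$ is superadditive. So the limits $b^\pm=\lim\nu^\pm(A_N)/N$ exist. Likewise $b_\iota=\lim\iota(A_N)/N$ exists and is within $2n/N$ of $\iota(A_N)/N$. It equals $n+2n\mu_\iota(\phi_S)$, and it lies in $[b^-,b^+]$.

  The same lemma gives $\nu^+(A_{kN})\le\nu^+(kA_N)+2nk$. Let $k\to\infty$ and use Lemma \ref{lemma:hb}:
  \begin{equation*}
    b^+\le\frac{\max_\iota\iota(A_N)+2n}{N}\le\max_\iota b_\iota+\frac{4n}{N}.
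  \end{equation*}
  Hence $b^+=\max b_\iota$. Similarly $\nu^-(A_{kN})\ge\nu^-(kA_N)-2nk$ gives $b^-=\min b_\iota$.
\end{proof}

From now on $n\ge12$, and we write:
\begin{equation*}
  p^+(h)=\max_{\iota\in\mathcal{I}}\mu_\iota(\varphi_h),\qquad p^-(h)=\min_{\iota\in\mathcal{I}}\mu_\iota(\varphi_h).
\end{equation*}
Note that $p^\pm(h)=k\,p^\pm(h/k)$ for integers $k\ge1$.

\subsection{A Mayer--Vietoris inequality}\label{sec:mv}

\begin{prop}\label{prop:mv}
  If $h_0,h_1\ge0$ have disjoint supports, then, for both signs:
  \begin{equation*}
    p^\pm(h_0+h_1)\le\max\set{p^\pm(h_0),p^\pm(h_1)}.
  \end{equation*}
\end{prop}
\begin{proof}
  Let $\epsilon=1/k$ be small, and let $S_i\ge0$ be the elementary function of $\varphi_{\epsilon h_i}$. It is invariant under $\mathrm{U}(1)\times G$, and it vanishes unless $f$ is within $O(\epsilon)$ of the support of $h_i$. For small $\epsilon$, the elementary function of $\varphi_{\epsilon(h_0+h_1)}$ is therefore $S_0+S_1$. Fix an odd $N$, and for $s\in[0,1]^2$ put:
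  \begin{equation*}
    g_i(w)=\sum_jS_i(w_j),\qquad F_s=Q_N-s_0g_0-s_1g_1.
  \end{equation*}
  Let $D$ be the closure of $\set{g_0g_1>0}$ in $V^N\setminus0$.

  \emph{No $F_s$ has a critical point in $D$.} At a critical point, $z_j-z_{j-1}=X_S(w_j)$, where $S=s_0S_0+s_1S_1$. Any quadratic form $q$ satisfies:
  \begin{equation*}
    q(z_j)-q(z_{j-1})=dq_{w_j}(X_S(w_j)).
  \end{equation*}
  By invariance of $S$, this vanishes when $q$ is $r$ or a component of $\Phi$. So, if $w\ne0$, the $z_j$ are all non-zero and $f(z_j)$ is independent of $j$. The numbers $f(w_j)$ then lie within $O(\epsilon)$ of each other, uniformly in $N$. Hence one of $g_0,g_1$ vanishes near $w$.

  At a point of $D$, the gradients $\nabla F_s$ thus form a compact convex set which misses $0$. Using a partition of unity on the sphere, choose a vector field $\zeta$ on $V^N\setminus0$, commuting with real scalars, so that for all $s$:
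  \begin{equation*}
    dF_s(\zeta)\le0\text{ everywhere},\qquad dF_s(\zeta)\le-\abs{w}^2\text{ on }D.
  \end{equation*}
  Its forward flow preserves each cone $U_s=\set{F_s<0}$. On a trajectory starting in some $U_s$, the function $F_s$ stays below a negative constant, so $\abs{w}$ stays bounded below. If such a trajectory remains in $D$, then all the functions $F_{s'}$ eventually become negative.

  Both $U_{11}\setminus(U_{10}\cup U_{01})$ and $(U_{10}\cap U_{01})\setminus U_{00}$ lie in $D$. So, for each of the inclusions:
  \begin{equation*}
    U_{10}\cup U_{01}\subset U_{11},\qquad U_{00}\subset U_{10}\cap U_{01},
  \end{equation*}
  the flow pushes every compact subset of the larger set into the smaller one. The inclusions are therefore weak equivalences. Since the actions are free, they are equivariant homotopy equivalences.

  By \eqref{eq:fourier}, $U_{00}\simeq[n(N-1)]$, and $n(N-1)$ is even. So Lemma \ref{lemma:pushout} applies to $A_N(S_0+S_1)$, with $A_i=A_N(S_i)$. Conclude by Lemma \ref{lemma:extreme}.
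\end{proof}

\subsection{A lower bound from $K$-theory}\label{sec:ktheory}

\begin{prop}\label{prop:ktheory}
  If $h(a)>\sqrt{2a}$ for all $a\in f(Y)$, then $p^+(h)\ge1/n$.
\end{prop}

The proof finds a large sphere bundle in the negative cone, and then computes its Euler class.

\subsubsection{A sphere bundle in the negative cone}

Let $B$ be the flag manifold of pairs $b=(\ell,\ell')$ of orthogonal lines in $\C^3$. With $\Pi$ denoting orthogonal projection, set:
\begin{equation*}
  q_b(z)=\abs{\Pi_\ell Z}^2-\abs{\Pi_{\ell'}Z}^2.
\end{equation*}
The Cauchy--Schwarz inequality gives $\pi q_b=\mathrm{tr}(\Phi(\Pi_\ell-\Pi_{\ell'}))\le r\sqrt{2f}$. Let $N$ be large and odd, and let $S$ be the elementary function of $\varphi_{h/N}$. Since $S=rh(f)/N+O(N^{-2})r$, we have:
\begin{equation}\label{eq:dominate}
  S>0\quad\text{and}\quad S>\tan(\pi/N)\,q_b\quad\text{on }V\setminus0,\text{ for all }b\in B.
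\end{equation}

Let $E_b\subset V^N$ be the sum of the non-positive eigenspaces of the Hermitian form $Q_N(w)-\tan(\pi/N)\sum_jq_b(w_j)$. By \eqref{eq:fourier}, it consists of the modes $k\le1$ in $\ell\otimes\C^4$, the modes $k\le-1$ in $\ell'\otimes\C^4$, and the modes $k\le0$ in the rest of $V$. These spaces form a complex vector bundle with class:
\begin{equation}\label{eq:class}
  E=\rho+4\ell-4\ell'\in K(B),\qquad\rho=n(N+1)/2.
\end{equation}

Let $\mathcal{E}\to B^m$ be the product of $m$ copies of $E$. Send $(w^1,\dots,w^m)\in\mathcal{E}$ to:
\begin{equation*}
  (w^1,u(w^1),\dots,w^m,u(w^m))\in V^{m(N+1)}.
\end{equation*}
Each block $(w^i,u(w^i))$ has alternating sum zero. By \eqref{eq:concat}, the value of $Q_{m(N+1)}$ at this point is $\sum_iQ_N(w^i)$. So \eqref{eq:dominate} shows that we have defined an equivariant map from the sphere bundle:
\begin{equation*}
  S(\mathcal{E})\longrightarrow A_{m(N+1)}(S).
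\end{equation*}

\subsubsection{Proof of Proposition \ref{prop:ktheory}}

Suppose that $A_{m(N+1)}(S)\preceq[2j]$ with $j>0$. By Lemma \ref{lemma:obstructions}(b), $(L-1)^j$ vanishes in $K(S(\mathcal{E})/\pm)=K_{C_2}(S(\mathcal{E}))$. By the equivariant Thom isomorphism \cite{Seg68}, it is therefore a multiple of the Euler class $\sum_i(-L)^i\Lambda^i\mathcal{E}$ in the ring:
\begin{equation*}
  K_{C_2}(B^m)=K(B^m)[L]/(L^2-1).
\end{equation*}
Setting $L=-1$ shows that $2^j$ is a multiple of $\Lambda(\mathcal{E})=\sum_i\Lambda^i\mathcal{E}$ in $K(B^m)$.

Put $y=\ell-1$ and $y'=\ell'-1$. The group $K(B)$ is free on $1,y,y',y^2,y'^2,y^2y'$, and $y^3=y'^3=y^2y'^2=0$. By \eqref{eq:class}, in $K(B)\otimes\Q$:
\begin{equation*}
  \kappa:=\frac{2^\rho}{\Lambda(E)}=\frac{(1+y'/2)^4}{(1+y/2)^4}=\left(1+2y'+\tfrac32y'^2\right)\left(1-2y+\tfrac52y^2\right).
\end{equation*}
So $2\kappa$ is integral and congruent to $y^2+y'^2\ne0$ modulo $2$. By the K\"unneth theorem, $(2\kappa)^{\otimes m}$ is not divisible by $2$. On the other hand:
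\begin{equation*}
  2^j/\Lambda(\mathcal{E})=2^{j-m\rho-m}(2\kappa)^{\otimes m}
\end{equation*}
is integral. Hence $j\ge m\rho+m$, and so:
\begin{equation*}
  \nu^+(A_{m(N+1)}(S))\ge nm(N+1)+2m-1.
\end{equation*}
Let $m\to\infty$. Lemma \ref{lemma:extreme} gives $p^+(h/N)\ge1/(n(N+1))$. Multiply by $N$ and let $N\to\infty$.\hfill$\square$

\subsection{An upper bound from mod $2$ cohomology}\label{sec:mod2}

\begin{prop}\label{prop:mod2}
  If $h(0)<0$, then $p^-(h)\le0$.
\end{prop}

The proof compares the flow with the family of all paths in $G$. In this subsection cohomology has coefficients in $\F_2$. Fix a small open geodesic ball $O\subset G$ about the identity. Each $g\in O$ has a small quadratic elementary function $S_g$, so each $\mathbf{g}\in O^N$ is a word, with quadratic form $F_{\mathbf{g}}$.

\subsubsection{The negative bundle over closed words}

For odd $N$, let $\Omega_N\subset O^N$ be the space of words whose product in $G$ is $1$. On this space, $F_{\mathbf{g}}$ has a kernel of constant dimension $2n$. So its negative eigenspaces form a real vector bundle $E^-$.

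\begin{lemma}\label{lemma:sw}
  The bundle $E^-$ has rank $n(N-1)$ and total Stiefel--Whitney class $1$.
\end{lemma}
\begin{proof}
  As a representation, $V$ is the sum of four copies of $\C^3$ and a trivial summand. Hence $E^-$ is the sum of four copies of a bundle $E_0$ and a trivial bundle. By \eqref{eq:stabilize}, the map $\Omega_N\to\Omega_{N+2}$ which appends $(1,1)$ changes $E_0$ and $E^-$ by trivial summands.

  Interpret words as broken geodesics, as in \cite[\S16]{Mil63}. The subdivision argument of Lemma \ref{lemma:words}(d), applied to compact families, shows that the telescope of the $\Omega_N$ is weakly equivalent to the based loop space $\Omega G$. This space is connected, so the rank can be computed at the constant word, using \eqref{eq:fourier}. Moreover, the Stiefel--Whitney classes of $E_0$ are pulled back from $\Omega G$.

  By \cite{Bot58}, $H_*(\Omega\mathrm{SU}(3))$ is the polynomial ring on classes $b_1,b_2$ of degrees $2,4$. The class $b_1$ is primitive, and the coproduct of $b_2$ is $b_2\otimes1+b_1\otimes b_1+1\otimes b_2$. The dual of the squaring map of $H^*(\Omega G)$ is thus the ring homomorphism with $b_2\mapsto b_1\mapsto0$. Its square vanishes in positive degrees, so every cohomology class of positive degree has fourth power zero. The total class of $E^-$ is the fourth power of that of $E_0$, and hence equals $1$.
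\end{proof}

\subsubsection{The negative cone over all words}

Let $P=O^N$, and consider the open set:
\begin{equation*}
  \mathcal{U}_N=\set{(\mathbf{g},w)\in P\times V^N:F_{\mathbf{g}}(w)<0},
\end{equation*}
with the involution $w\mapsto-w$.

\begin{lemma}\label{lemma:height}
  There is a constant $C$ so that $\eta^{nN+C}=0$ in $H^*(\mathcal{U}_N/\pm)$ for all large odd $N$.
\end{lemma}
\begin{proof}
  Choose an even number $m$ and a finite open cover of $G$ by sets $G_i$, each with a continuous map $G_i\to O^m$ which sends $g$ to a word with product $g^{-1}$. Let $P_i\subset P$ consist of the words whose product lies in $G_i$. Put $c=2nm$ and $d=n(N+m-1)$, and take $N$ so large that $d\ge c$.

  For open $W\subset P$, consider the map of $\F_2[\eta]$-modules:
  \begin{equation*}
    \tau:M(W):=H^*_{C_2}(W\times V^N,\mathcal{U}_N|_W)\longrightarrow H^*_{C_2}(W\times V^N)=H^*(W)[\eta].
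  \end{equation*}
  We claim that, if $W$ lies in some $P_i$, then:
  \begin{equation}\label{eq:local}
    \eta^c\ker\tau=0,\qquad\eta^dH^*(W)[\eta]\subset\mathrm{im}\,\tau\subset\eta^{d-c}H^*(W)[\eta].
  \end{equation}

  To see this, close up each word in $W$ by appending the $m$ chosen letters. This gives a map $W\to\Omega_{N+m}$, and a family of forms on $V^{N+m}$ which restricts to $F_{\mathbf{g}}$ on $V^N$. Let $\tau':M'\to H^*(W)[\eta]$ be the corresponding map. By the Thom isomorphism for $E^-$, it is multiplication by the equivariant Euler class. By Lemma \ref{lemma:sw}, this class is $\eta^d$. So $\tau'$ is injective, with image $\eta^dH^*(W)[\eta]$.

  The inclusion $e:V^N\to V^{N+m}$ has codimension $c$. It induces a restriction map $e^*:M'\to M(W)$ and a Gysin map $e_!:M(W)\to M'$, which satisfy:
  \begin{equation*}
    e^*e_!=\eta^c,\qquad\tau e^*=\tau',\qquad\tau'e_!=\eta^c\tau.
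  \end{equation*}
  These identities give \eqref{eq:local}.

  Now let $\mathsf{E}_s$ be the Mayer--Vietoris spectral sequence of the cover $\set{P_i}$ for ordinary cohomology, and let $\mathsf{E}_s(M)$ be the one converging to $M(P)$. The map $\tau$ gives a morphism $\mathsf{E}_s(M)\to\mathsf{E}_s[\eta]$. By \eqref{eq:local} and induction on $s$, it takes values in the spectral sequence $\eta^{d-c}\mathsf{E}_s[\eta]$. On the first page, the map:
  \begin{equation*}
    \mathsf{E}_s(M)\longrightarrow\eta^{d-c}\mathsf{E}_s[\eta]
  \end{equation*}
  has kernel and cokernel killed by $\eta^c$. Passing to homology at most doubles this exponent, and the number of pages is bounded by the size of the cover. So on the last page the cokernel is killed by $\eta^{c'}$, with $c'$ independent of $N$.

  Since $P$ is contractible, $\mathsf{E}_\infty[\eta]=H^*(P)[\eta]=\F_2[\eta]$. Therefore $\eta^{d-c+c'}$ lies in the image of $M(P)$, and so it vanishes on $\mathcal{U}_N$.
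\end{proof}

\subsubsection{Proof of Proposition \ref{prop:mod2}}

For a traceless Hermitian matrix $\xi$, the Hamiltonian $\mathrm{tr}(\xi\Phi)$ generates $\exp(2\pi it\xi)\in G$. Since $h(0)<0$, there is a constant $C_0$ with $h(f)<C_0f$ on $Y$. For $v\in V\setminus0$ let $\xi(v)=C_0\Phi(v)/r(v)$, a bounded function which is invariant under non-zero real scalars. Then:
\begin{equation*}
  r(v)h(f(v))<\mathrm{tr}(\xi(v)\Phi(v)).
\end{equation*}
Let $\epsilon=1/k$ be small, and let $S$ be the elementary function of $\varphi_{\epsilon h}$. Then $g(v)=\exp(2\pi i\epsilon\xi(v))$ lies in $O$, and \eqref{eq:hj} gives $S(v)\le S_{g(v)}(v)$.

Let $F$ be the function of the word $(S,\dots,S)$ of odd length $N$. When $F(w)<0$, define:
\begin{equation*}
  \chi_j=\min\set{1,\frac{2N\abs{w_j}^2}{\abs{F(w)}}},\qquad g_j=\exp(2\pi i\epsilon\chi_j\xi(w_j)),
\end{equation*}
with $g_j=1$ if $w_j=0$. The word $\mathbf{g}(w)$ is a continuous even function of $w$. If $\chi_j=1$, then $S(w_j)\le S_{g_j}(w_j)$. Otherwise:
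\begin{equation*}
  \abs{S(w_j)-S_{g_j}(w_j)}\le\abs{w_j}^2<\frac{\abs{F(w)}}{2N}.
\end{equation*}
Hence $F_{\mathbf{g}(w)}(w)\le F(w)/2<0$. So $w\mapsto(\mathbf{g}(w),w)$, restricted to unit vectors, is an equivariant map $A_N(S)\to\mathcal{U}_N$. Lemmas \ref{lemma:height} and \ref{lemma:obstructions}(a) give $\nu^-(A_N(S))\le nN+C$, and Lemma \ref{lemma:extreme} gives $p^-(\epsilon h)\le0$.\hfill$\square$

\subsection{Proof of Theorem \ref{theorem:main}}\label{sec:proof}

\subsubsection{Measures}

For $\iota\in\mathcal{I}$, the functional $h\mapsto\mu_\iota(\varphi_h)$ is additive, because the flows commute. By Proposition \ref{prop:properties}, it is non-negative when $h\ge0$ on $f(Y)$, and it takes the value $t$ on the constant function $t$. Hence:
\begin{equation*}
  \mu_\iota(\varphi_h)=\int h\,dm_\iota
\end{equation*}
for a probability measure $m_\iota$ on the compact interval $f(Y)$. These measures form a weakly compact set, since they depend continuously on $\iota\in\mathcal{I}$. Let $\Sigma$ be the closure of the union of their supports.

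\subsubsection{Every point of $\Sigma$ gives a Dirac measure}

Let $a\in\Sigma$, and let $W$ be an open interval containing $a$. Choose $h_0\ge0$ supported in $W$ with $h_0(a)>0$. Then $p^+(h_0)>0$, and we rescale so that $p^+(h_0)=1$. Choose $h_1$ with values in $[0,1]$, equal to $1$ outside $W$, whose support is disjoint from that of $h_0$.

Proposition \ref{prop:mv} gives $p^+(h_0+h_1)\le1$. So a measure $m_\iota$ with $\int h_0\,dm_\iota=1$ has $\int h_1\,dm_\iota=0$, and is concentrated on $W$. Shrinking $W$ and using compactness, we find $\iota(a)\in\mathcal{I}$ with $m_{\iota(a)}=\delta_a$. Consequently:
\begin{equation}\label{eq:maxmin}
  p^+(h)=\max_\Sigma h,\qquad p^-(h)=\min_\Sigma h.
\end{equation}

\subsubsection{The set $\Sigma$ is an interval}

Suppose that $\Sigma=\Sigma_0\sqcup\Sigma_1$, with both parts closed and non-empty. Choose $h_0,h_1\ge0$ with disjoint supports and with $h_i=1$ on $\Sigma_i$. By \eqref{eq:maxmin}, $p^-(h_0+h_1)=1$, while $p^-(h_0)=p^-(h_1)=0$. This contradicts Proposition \ref{prop:mv}.

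\subsubsection{Conclusion}

By \eqref{eq:maxmin}, Proposition \ref{prop:mod2} shows that $0\in\Sigma$. Proposition \ref{prop:ktheory}, applied to smooth functions approximating $\sqrt{2a}$ from above, shows that $\max\Sigma\ge1/(2n^2)$. Therefore $\Sigma$ contains $[0,1/(2n^2)]$.

For $a$ in this interval, set $\mu_a=\mu_{\iota(a)}$. Property (i) holds by construction. Monotonicity, (ii) and (iv) follow from Proposition \ref{prop:properties}, and (iii) follows from Proposition \ref{prop:loops}.\hfill$\square$

\end{document}
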